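\documentclass[12pt,a4paper,parskip=half]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ddd}[theorem]{Definition}

\newcommand{\LCH}{\mathbf{LCH}}
\newcommand{\CH}{\mathbf{CH}}
\newcommand{\Stk}{\mathbf{Stk}}
\newcommand{\Fin}{\mathbf{Fin}}
\newcommand{\Ch}{\mathbf{Ch}}
\newcommand{\An}{\mathbf{An}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\PrL}{\mathbf{Pr}^{L}_{\mathrm{st}}}
\newcommand{\Shv}{\mathrm{Shv}}
\newcommand{\ShvBr}{\mathrm{Shv}^{\mathrm{Br}}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\op}{\mathrm{op}}
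\newcommand{\pt}{\mathrm{pt}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\DeclareMathOperator*{\colim}{colim}

\title{A characterization of six functor formalisms on \'etale groupoids, with applications to $E$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a six functor formalism on \'etale stacks with canonical descent and finitary, homotopy invariant cohomology is determined on all separated stacks by its restriction to finite groupoids: it is the formalism of Bredon sheaves with these coefficients. Equivariant $E$-theory is an example. It follows that the Baum--Connes localization of the $E$-theory of any second countable Hausdorff \'etale groupoid is a category of sheaves. We also obtain a Chern character isomorphism for the topological $K$-theory of all such groupoids, with no condition on torsion or dimension. This proves the rational HK conjecture in the revised form of Deeley and Willett.
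\end{abstract}

\tableofcontents

\section{Introduction}

Bunke and Volpe \cite{BV}, following Zhu \cite{Zhu}, showed that a short list of axioms forces a six functor formalism $D$ on locally compact Hausdorff spaces to be $\Shv(-,D(\pt))$. Bunke \cite{Bu} used their theorem to identify the $E$-theory of $C^{*}$-algebras over a space with a category of sheaves. Most applications of bivariant $K$-theory, in index theory, in dynamics and around the Baum--Connes conjecture, involve a group or a groupoid in place of a space. One would like to know whether these equivariant theories are sheaf theories as well. We answer this question for \'etale groupoids.

Two new features appear. First, the value at a point no longer suffices. For a finite group $H$, equivariant $E$-theory is finer than the category of objects of $E$ with an $H$-action. The coefficients must therefore consist of the whole restriction $\cC$ of $D$ to finite groupoids. Second, as the Baum--Connes conjecture suggests, for a groupoid which is not proper one should expect finite groups to control only a localization of $D$.

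The sheaves which occur are as follows. If a finite group $H$ acts on a space $U$, then $U/H$ carries a sheaf $\cO$ of commutative algebras in $\cC(BH)$, whose stalk at an orbit is the algebra of functions on that orbit. A \emph{Bredon sheaf} on $[U/H]$ is an $\cO$-module. A Bredon sheaf on an \'etale stack $\fX$ is a compatible family of such modules, indexed by the maps $[U/H]\to\fX$. The resulting category $\ShvBr(\fX,\cC)$ depends only on $\fX$ and $\cC$.

Let $\Stk$ be the $(2,1)$-category of quotient stacks of second countable, locally compact Hausdorff \'etale groupoids. We call the stack of a proper groupoid separated. Our main result is the following.

\begin{theorem}[Theorems \ref{thm:sep} and \ref{thm:loc}]\label{intro:main}
Let $D$ be a six functor formalism on $\Stk$ and let $\cC$ be its restriction to finite groupoids. Suppose that
\begin{enumerate}
\item $D$ has canonical descent;
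\item for every finite group $H$, the cohomology theory $\Gamma^{D}_{H}$ is finitary and homotopy invariant.
\end{enumerate}
Then there is a natural symmetric monoidal functor
$$\rho:D(\fX)\to\ShvBr(\fX,\cC)\ ,$$
which is an equivalence for every separated $\fX$. If $D$ has \'etale pushforwards, then $\rho$ has a fully faithful left adjoint $\lambda$ for every $\fX$.
\end{theorem}

We apply this to the equivariant $E$-theory $E^{G}$ of an \'etale groupoid $G$ with unit space $X$. As in \cite{BD,Bu}, this category is defined by a universal property. The coefficients $\underline{E}$ are the categories $E^{H}$ of the finite groups $H$.

\begin{theorem}[Proposition \ref{prop:E} and Theorem \ref{thm:BC}]\label{intro:E}
Equivariant $E$-theory satisfies all assumptions of Theorem \ref{intro:main}. For every \'etale groupoid $G$, the functor
$$\rho:E^{G}\to\ShvBr([X/G],\underline{E})$$
is the Baum--Connes localization: for a separable $G$-$C^{*}$-algebra $A$, the domain $\Ktop_{*}(G,A)$ of the assembly map is the $K$-theory of the crossed product of $\lambda\rho(A)$. If $G$ has the Haagerup property, for instance if it is amenable, then $\rho$ is an equivalence.
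\end{theorem}

If the isotropy groups are torsion free, the target is the category of $G$-equivariant $E$-valued sheaves on $X$.

Our last result is a computation of the classical groups $\Ktop_{*}(G)$. Let $\hat G$ be the groupoid of the conjugation action of $G$ on its isotropy elements of finite order, and let $H_{*}$ denote Crainic--Moerdijk homology \cite{CM}.

\begin{theorem}[Theorem \ref{thm:chern}]\label{intro:chern}
For every second countable, locally compact Hausdorff \'etale groupoid $G$ there is an isomorphism
$$\Ktop_{*}(G)\otimes\C\ \cong\ \bigoplus_{k\in\Z}H_{*+2k}(\hat G,\C)\ .$$
If the Baum--Connes assembly map of $G$ is a rational isomorphism, then the left side is $K_{*}(C^{*}_{r}(G))\otimes\C$.
\end{theorem}

Isomorphisms of this kind go back to Baum and Connes \cite{BC}, and were established for discrete groups and their actions by L\"uck \cite{Lu} and Raven \cite{Ra}. For ample groupoids, Matui \cite{Ma} conjectured that $K$-theory agrees with periodized homology. Scarparo \cite{Sc} showed that torsion makes this fail even rationally. Deeley and Willett \cite{DW} proposed the formula of Theorem \ref{intro:chern} as the correct rational statement and proved it for transformation groupoids. Proietti and Yamashita \cite{PY} proved it for ample groupoids with torsion free isotropy. We know of no earlier treatment of general \'etale groupoids.

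The closest predecessor of Theorem \ref{intro:main} besides \cite{BV} is the work of Arnone, Mukherjee and Nikolaus \cite{AMN}. They characterize cohomology theories on spaces with an action of a fixed finite group, and our sheaf $\cO$ is a multiplicative form of their Bredon sheaf cohomology. Describing restriction to a subgroup by modules follows \cite{BDS,MNN}. The view of the assembly map as a localization is due to Meyer and Nest \cite{MN}, and to B\"onicke and Proietti \cite{BP} for \'etale groupoids. We use the results of \cite{BP} to pass to the classical invariants. Building a Chern character from Artin induction is L\"uck's idea \cite{Lu}.

\section{Definitions}

This section fixes the geometric setting, states the conditions that we impose on a formalism, and constructs the category of Bredon sheaves.

\subsection{\'Etale stacks and charts}

All spaces and groupoids are second countable, locally compact and Hausdorff. We write $\LCH$ for the category of such spaces and $\CH$ for the subcategory of compact ones. For an \'etale groupoid $G$ we denote the unit space by $X$, the isotropy groups by $G^{x}_{x}$ and the nerve by $G^{(\bullet)}$.

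Let $\Stk$ be the $(2,1)$-category of those stacks on $\LCH$ which are equivalent to some $[X/G]$. It is essentially small and has finite limits. We give it the topology of coverings by open substacks. A map is \emph{representable} if its pullback along every map from a space is a space. All diagonals are representable, and representable maps to $[X/G]$ are the same as $G$-spaces. \'Etale maps, proper maps and embeddings are representable by definition. The stack $[X/G]$ is \emph{separated} if the groupoid $G$ is proper. We let $\Fin\subseteq\Stk$ be the full subcategory of finite groupoids and put $BH=[\pt/H]$.

\begin{ddd}
A \emph{chart} $c$ is a representable map $q_{c}:\fU_{c}\to B_{c}$, where $B_{c}=BH$ for a finite group $H$. Thus $\fU_{c}=[U/H]$ for an $H$-space $U$, and we put $|c|=U/H$. Charts form a full subcategory $\Ch$ of the arrow category of $\Stk$.

A \emph{chart over $\fX$} is a chart together with a map $p_{c}:\fU_{c}\to\fX$. It is \emph{\'etale} if $p_{c}$ is. We write $\Ch_{/\fX}$ for the category of charts over $\fX$.
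\end{ddd}

The category $\Ch_{/\fX}$ has binary products, given by $\fU_{c}\times_{\fX}\fU_{d}\to B_{c}\times B_{d}$, and products of \'etale charts are \'etale. For a locally closed subset $T$ of $|c|$ we write $c_{T}$ for the part of $c$ over $T$. The natural map
$$r_{c}:\fU_{c}\to|c|\times B_{c}$$
is proper, since it is the quotient of $U\to U/H$ by $H$.

\begin{lem}\label{lem:slice}
Let $\fX=[X/G]$.
\begin{enumerate}
\item Every finite subgroup $K\subseteq G^{x}_{x}$ extends to an open subgroupoid $V\rtimes K$ of $G$, with $V$ a neighbourhood of $x$. This gives an \'etale chart $[V/K]\to\fX$. If $\fX$ is separated and $K=G^{x}_{x}$, it can be chosen to be an open embedding.
\item Every map from a separated stack to $\fX$ factors locally through charts as in (1).
\item For a chart $c$ with $B_{c}=BH$, the space $|c|$ has a finite filtration by closed subsets such that each stratum is covered by relatively open subsets $T$ with $c_{T}\simeq(T\times BK\to BH)$ for some $K\subseteq H$.
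\end{enumerate}
\end{lem}

We call the subsets $T$ in (3) the \emph{pieces} of $c$.

\begin{proof}
(1) Choose open bisections $S_{k}\ni k$ with $S_{1}=X$. Over a small neighbourhood of $x$ they are pairwise disjoint, and $S_{k}S_{l}$ agrees with $S_{kl}$. Let $V$ be the intersection of the translates of a sufficiently small neighbourhood. If $G$ is proper and $K=G^{x}_{x}$, then the image of $G\setminus(V\rtimes K)$ in $X\times X$ is closed and misses $(x,x)$. After shrinking $V$ we therefore have $V\rtimes K=G|_{V}$.

(2) By (1), near a given point the source is $[W/L]$, where $L$ is finite and fixes the corresponding point $w$. Let $K$ be the image of $L$ in an isotropy group of $G$. The pullback of $[V/K]\to\fX$ is an \'etale $L$-space over $W$ with a fixed point above $w$. A small invariant neighbourhood of this point gives a local section.

(3) Filter $U/H$ by the closed subsets on which the stabilizers have order at least $m$. Near an orbit with stabilizer $K$ we have $U=H\times_{K}V$, and the points with a stabilizer of order $|K|$ form $H/K\times V^{K}$.
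\end{proof}

The following form of the \v{C}ech argument will be used repeatedly.

\begin{lem}\label{lem:cech}
Let $\cI$ be a small $\infty$-category with binary products and let $u:\cI\to\cE$ preserve them. Then the colimit of the presheaves represented by the $u(i)$ is the sieve generated by the $u(i)$.
\end{lem}

\begin{proof}
The value of the colimit at $e$ is the realization of the category of pairs $(i,e\to u(i))$. This category has binary products, so it is empty or weakly contractible.
\end{proof}

Thus, if $\cE$ is a site and $\Phi$ is a sheaf, then $\lim_{\cI^{\op}}\Phi\circ u$ depends only on the sheafification of this sieve. It is the value of $\Phi$ on the final object if the sieve is covering. The dual statement holds for cosheaves.

\subsection{Six functor formalisms and descent}

We transfer the definitions of \cite[Section 2]{BV} to stacks.

\begin{ddd}\label{def:6ff}
A \emph{six functor formalism on $\Stk$} is a functor $D:\Stk^{\op}\to\CAlg(\PrL)$ with the following properties.
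\begin{enumerate}
\item For an open embedding $j$, the functor $j^{*}$ has a left adjoint $j_{!}$, which satisfies base change and the projection formula.
\item For a proper map $f$, the right adjoint $f_{*}$ of $f^{*}$ preserves colimits and satisfies base change and the projection formula.
\item In a cartesian square of open embeddings and proper maps, the canonical map $j_{!}f'_{*}\to f_{*}j'_{!}$ is an equivalence.
\end{enumerate}
It has \emph{\'etale pushforwards} if for every \'etale map $p$ the functor $p^{*}$ has a left adjoint $p_{\sharp}$ which satisfies base change and the projection formula.
\end{ddd}

\begin{ddd}
The formalism $D$ has \emph{canonical descent} if
\begin{enumerate}
\item $D(\emptyset)\simeq0$;
\item an open embedding $j$ and its closed complement $i$ give a recollement, with cofibre sequence $j_{!}j^{*}\to\id\to i_{*}i^{*}$;
\item $D$ sends directed unions of open substacks to limits.
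\end{enumerate}
\end{ddd}

Such a $D$ is a sheaf on $\Stk$: the recollements give descent for coverings with two members, and (3) treats directed coverings. By Lemma \ref{lem:slice}(3), the restrictions to the pieces of a chart $c$ are then jointly conservative, both on $D(\fU_{c})$ and on $D(|c|\times B_{c})$.

\begin{ddd}
For a finite group $H$ define
$$\Gamma^{D}_{H}:\CH^{\op}\to D(BH)\ ,\qquad T\mapsto(T\times BH\to BH)_{*}1\ .$$
It is \emph{finitary} if it sends sequential limits to colimits. It is \emph{homotopy invariant} if it inverts the projections $T\times[0,1]\to T$.
\end{ddd}

\subsection{Bredon sheaves}

Let $\cC:\Fin^{\op}\to\CAlg(\PrL)$ be the restriction of a six functor formalism. The constructions of this subsection use nothing but $\cC$.

Let $\Ch_{0}\subseteq\Ch$ consist of the charts for which $\fU_{c}$ is a finite groupoid. The functor $c\mapsto\CAlg(\cC(B_{c}))$ classifies a cocartesian fibration over $\Ch^{\op}$. The algebras $q_{c,*}1$, with their base change maps, form a section of it over $\Ch_{0}^{\op}$. Let $\cO^{\mathrm{pre}}$ be the relative left Kan extension of this section to $\Ch^{\op}$ \cite[Section 4.3.2]{HTT}.

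Every map from $c$ to an object $c_{0}$ of $\Ch_{0}$ factors universally through the pullback of $c_{0}$ to $B_{c}$. For $\fU_{c}=[U/H]$ we therefore have
\begin{equation}\label{eq:pre}
\cO^{\mathrm{pre}}(c)\simeq\colim_{U\to Z}\cO(Z)\ ,\qquad\cO(Z):=([Z/H]\to BH)_{*}1\ .
\end{equation}
Here the colimit is filtered and runs over the equivariant continuous maps to finite $H$-sets $Z$.

Let $\cO_{c}\in\CAlg(\Shv(|c|,\cC(B_{c})))$ be the sheafification of $W\mapsto\cO^{\mathrm{pre}}(c_{W})$. These presheaves all arise from one section by restriction along $(c,W)\mapsto c_{W}$. Hence for morphisms $c\to c'$ we have coherent algebra maps from the pullback of $\cO_{c'}$ to $\cO_{c}$. Extension of scalars gives a functor
$$\cS:\Ch^{\op}\to\CAlg(\PrL)\ ,\qquad\cS(c):=\Mod_{\cO_{c}}\big(\Shv(|c|,\cC(B_{c}))\big)\ .$$

\begin{ddd}
The category of \emph{Bredon sheaves} on $\fX$ with coefficients in $\cC$ is
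$$\ShvBr(\fX,\cC):=\lim_{c\in(\Ch_{/\fX})^{\op}}\cS(c)\ .$$
It is functorial in $\fX$, being a right Kan extension along $c\mapsto\fU_{c}$.
\end{ddd}

We record how $\cO_{c}$ restricts to subspaces.

\begin{lem}\label{lem:O}
For a locally closed subset $T\subseteq|c|$ the map $\cO_{c}|_{T}\to\cO_{c_{T}}$ is an equivalence. If $c=(T\times BK\to BH)$, then $\cO_{c}$ is the constant sheaf with value $\cO(H/K)$.
\end{lem}

\begin{proof}
For a finite $H$-set $Z$ let $h_{Z}$ be the sheaf of sets on $U/H$ whose sections over $W$ are the equivariant continuous maps from the preimage of $W$ to $Z$. Filtered colimits of algebras are computed on underlying objects. So \eqref{eq:pre} expresses the underlying sheaf of $\cO_{c}$ as the coend
$$\cO_{c}\simeq\int^{Z}h_{Z}\otimes\cO(Z)\ .$$
An orbit is an equivariant retract of a neighbourhood. Hence the stalk of $h_{Z}$ at an orbit is the set of equivariant maps from that orbit to $Z$. Isomorphisms of sheaves of sets are detected on stalks, so the formation of $h_{Z}$ commutes with restriction to $T$. Restriction also commutes with the coend, which proves the first assertion.

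If $U=T\times H/K$, then $h_{Z}$ is constant with value $\mathrm{Map}^{H}(H/K,Z)$. The second assertion follows from the Yoneda lemma.
\end{proof}

\section{The main result}

Throughout this section $D$ is a six functor formalism on $\Stk$ which has canonical descent and whose cohomology theories $\Gamma^{D}_{H}$ are finitary and homotopy invariant. We put $\cC=D|_{\Fin}$. We first compare $\cS(c)$ with $D(\fU_{c})$ and then pass to arbitrary stacks.

\subsection{The transformation $\cB$}

By \cite[Proposition 3.4]{BV} there is a natural symmetric monoidal functor $\Shv(T,\Sp)\to D(T)$. It sends the extension by zero $1_{W}$ of the unit on an open subset $W$ to the corresponding object of $D(T)$. Together with pullback from $B=BH$ it gives functors
$$b:\Shv(T,\cC(B))\simeq\Shv(T,\Sp)\otimes\cC(B)\to D(T\times B)\ ,$$
natural in $T$ and $B$. For fixed $B$ this is the comparison map of \cite{BV} for the formalism $D(-\times B)$. In particular it commutes with extension by zero.

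For a chart $c$ put
$$\phi_{c}:=r_{c}^{*}\circ b:\Shv(|c|,\cC(B_{c}))\to D(\fU_{c})\ ,$$
and let $\psi_{c}$ be its right adjoint. By adjunction, $\psi_{c}(1)$ is the sheaf $W\mapsto q_{c_{W},*}1$.

The algebras $q_{c,*}1$ form a section over all of $\Ch^{\op}$, which extends the one used to define $\cO^{\mathrm{pre}}$. The universal property of the Kan extension, followed by sheafification, gives algebra maps
$$\theta_{c}:\cO_{c}\to\psi_{c}(1)\ ,$$
natural in $c$. Their adjoints $\phi_{c}(\cO_{c})\to1$ define a natural symmetric monoidal functor
$$\cB_{c}:\cS(c)\to D(\fU_{c})\ ,\qquad M\mapsto\phi_{c}(M)\otimes_{\phi_{c}(\cO_{c})}1\ .$$

\subsection{Properties of $\cB$}

We start with trivial actions. Here we need a variant of the theorem of Bunke and Volpe for second countable spaces. That homotopy invariance can replace dualizability is indicated in \cite[Remark 3.15]{BV}. The last step is the usual argument by resolution of the diagonal.

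\begin{prop}\label{prop:trivial}
The functor $b:\Shv(T,\cC(BH))\to D(T\times BH)$ is an equivalence.
\end{prop}

\begin{proof}
By \cite[Lemma 3.12]{BV}, $b$ induces a natural map from sheaf cohomology to $\Gamma^{D}_{H}$. It is an equivalence on the empty space and on the point. Both theories are homotopy invariant, and by localization they have Mayer--Vietoris squares for finite closed coverings. So the map is an equivalence on finite polyhedra. Both theories are finitary, and every compact metrizable space is a sequential limit of finite polyhedra. So the map is an equivalence on $\CH$.

In \cite[Corollary 3.14 and Theorem 3.16]{BV}, full faithfulness of $b$ on $T$ is deduced from this statement for the compact subspaces of $T$. Their other hypotheses enter that deduction only through this statement. Hence $b$ is fully faithful, and its image is a localizing subcategory.

For essential surjectivity we may assume that $T$ is compact, since $b$ commutes with restriction to open subsets. We suppress the factor $BH$, and write $p$ for the projection to the point and $\Delta$ for the diagonal of $T$. For any $F$ we have
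$$F\simeq\pr_{2,*}(\pr_{1}^{*}F\otimes\Delta_{*}1)\ .$$
By localization, $\Delta_{*}1$ is the cofibre of $1_{(T\times T)\setminus\Delta}\to1$. Open boxes form a basis of $T\times T$ which is closed under intersections. So $\Delta_{*}1$ lies in the localizing subcategory generated by the objects $\pr_{1}^{*}1_{V}\otimes\pr_{2}^{*}1_{W}$. Base change and the projection formula give
$$\pr_{2,*}\big(\pr_{1}^{*}(F\otimes1_{V})\otimes\pr_{2}^{*}1_{W}\big)\simeq p^{*}p_{*}(F\otimes1_{V})\otimes1_{W}\ ,$$
which lies in the image of $b$. As $\pr_{2,*}$ preserves colimits, so does $F$.
\end{proof}

From now on we use $b$ to identify $\phi_{c}$ with $r_{c}^{*}$ and $\psi_{c}$ with $r_{c,*}$.

\begin{prop}\label{prop:chart}
For every chart $c$ the functor $\cB_{c}$ is an equivalence.
\end{prop}

\begin{proof}
Since $r_{c}$ is proper, $r_{c,*}$ preserves colimits, satisfies the projection formula and commutes with restriction to the pieces of $c$. Over a piece $T$, the map $r_{c}$ becomes
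$$r:T\times BK\to T\times BH\ .$$

We claim that $r_{c,*}$ is conservative. The diagonal of $r$ is an open and closed embedding. By base change $r^{*}r_{*}\simeq\pr_{1,*}\pr_{2}^{*}$, and the diagonal splits off a copy of the identity functor. Thus $r_{*}$ is conservative. Restriction to the pieces is jointly conservative, so the claim follows.

By the monadicity criterion \cite[Proposition 5.29]{MNN}, the three properties of $r_{c,*}$ (preservation of colimits, projection formula and conservativity) imply that the canonical functor
$$\Mod_{\psi_{c}(1)}\big(\Shv(|c|,\cC(B_{c}))\big)\to D(\fU_{c})$$
is an equivalence. It remains to show that $\theta_{c}$ is an equivalence. By Lemma \ref{lem:O} and proper base change, its restriction to a piece $T$ is $\theta_{c_{T}}$. By the same lemma, $\theta_{c_{T}}$ is the map from the constant sheaf $\cO(H/K)$ to $r_{*}1$. This is the base change map for the proper map $BK\to BH$ along $T\times BH\to BH$, so it is an equivalence.
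\end{proof}

\subsection{Proofs of the main theorems}

Using Proposition \ref{prop:chart} we define the natural symmetric monoidal functor
$$\rho:D(\fX)\to\lim_{c\in(\Ch_{/\fX})^{\op}}D(\fU_{c})\simeq\ShvBr(\fX,\cC)\ .$$
By Lemma \ref{lem:cech}, the limit is the value of the sheaf $D$ on the sieve generated by all charts over $\fX$. By Lemma \ref{lem:slice}(2), the \'etale charts generate a sieve with the same sheafification. So the limit may also be taken over the \'etale charts.

\begin{theorem}\label{thm:sep}
If $\fX$ is separated, then $\rho$ is an equivalence. Hence, on separated stacks, $D$ is naturally equivalent to $\ShvBr(-,\cC)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:slice}(1), the sieve generated by the charts contains an open covering of $\fX$.
\end{proof}

\begin{kor}\label{kor:kernel}
Let $\fX=[X/G]$ be arbitrary.
\begin{enumerate}
\item We have $\rho(F)\simeq0$ if and only if $F$ pulls back to zero along every representable map $T\times BK\to\fX$ with $T$ a space and $K$ finite.
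\item If the isotropy groups of $G$ are torsion free, then
$$\ShvBr(\fX,\cC)\simeq\lim_{\Delta}\Shv(G^{(\bullet)},D(\pt))\ .$$
\end{enumerate}
\end{kor}

\begin{proof}
(1) The stacks $T\times BK$ are charts, which gives one implication. For the other, restrict to the pieces of the \'etale charts.

(2) By Lemma \ref{lem:slice}(2), the sieve generated by $X\to\fX$ has the same sheafification as the sieve generated by the charts. The value of $D$ on it is the limit over the \v{C}ech nerve $G^{(\bullet)}$. Now apply Proposition \ref{prop:trivial}.
\end{proof}

For the rest of this section assume that $D$ has \'etale pushforwards.

\begin{lem}\label{lem:cover}
Let $\cI$ have binary products and let $i\mapsto(p_{i}:\fY_{i}\to\fY)$ be a functor to $\Stk_{/\fY}$ which preserves them. Suppose that the $p_{i}$ are \'etale and generate a covering sieve. Then $\colim_{i}p_{i,\sharp}p_{i}^{*}F\to F$ is an equivalence for every $F$ in $D(\fY)$.
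\end{lem}

\begin{proof}
For every $F'$, the assignment $f\mapsto\map(f^{*}F,f^{*}F')$ is a sheaf on $\Stk_{/\fY}$. Apply Lemma \ref{lem:cech} to it.
\end{proof}

\begin{theorem}\label{thm:loc}
For every $\fX$ the functor $\rho$ has a fully faithful left adjoint $\lambda$. Its image is the localizing subcategory generated by the images of the $p_{c,\sharp}$ for the \'etale charts $c$. We have
$$\lambda\rho(F)\simeq P\otimes F\ ,\qquad P:=\colim_{c\ \text{\'etale}}p_{c,\sharp}1\ ,$$
and $f^{*}P\to1$ is an equivalence for every map $f$ from a separated stack to $\fX$.
\end{theorem}

\begin{proof}
The left adjoint sends a compatible family $(F_{c})$, indexed by the \'etale charts, to $\colim_{c}p_{c,\sharp}F_{c}$. Fix an \'etale chart $d$ and let $\pi_{c}:\fU_{c\times d}\to\fU_{d}$ be the projection. Base change and the compatibility of the family give
$$p_{d}^{*}\colim_{c}p_{c,\sharp}F_{c}\simeq\colim_{c}\pi_{c,\sharp}F_{c\times d}\simeq\colim_{c}\pi_{c,\sharp}\pi_{c}^{*}F_{d}\ .$$
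The map $\pi_{d}$ has a section, so by Lemma \ref{lem:cover} the counits identify this colimit with $F_{d}$. The unit of the adjunction $\lambda\dashv\rho$ at $d$ is a section of this equivalence. Hence $\lambda$ is fully faithful.

The formula for $\lambda\rho$ follows from the projection formula. The last assertion follows from base change, Lemma \ref{lem:slice}(2) and Lemma \ref{lem:cover}. It gives $P\otimes p_{c,\sharp}F\simeq p_{c,\sharp}(p_{c}^{*}P\otimes F)\simeq p_{c,\sharp}F$. So the image of $\lambda$ contains the stated generators, and by its formula it is generated by them.
\end{proof}

\section{Applications to $E$-theory}

We now verify the axioms for equivariant $E$-theory, identify $\rho$ with the Baum--Connes localization, and compute the object $P$ with complex coefficients.

\subsection{The formalism $E$}

For a space $T$ let $C^{*}(T)$ be the category of separable $C_{0}(T)$-algebras, with the maximal tensor product over $T$. These symmetric monoidal categories are contravariant in $T$ and satisfy descent for open coverings. Put $C^{*}(\fX)=\lim_{T\to\fX}C^{*}(T)$. For $\fX=[X/G]$ this is the category of separable $G$-$C^{*}$-algebras of \cite{LG}.

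For a representable map $f:\fY\to\fX$, given by a $G$-space $Y$, the functor $f_{!}$ regards a $G\ltimes Y$-algebra as a $G$-algebra. It satisfies base change and the projection formula. It is left adjoint to $f^{*}$ if $f$ is an open embedding, and right adjoint to $f^{*}$ if $f$ is proper. These adjunctions satisfy the compatibilities of Definition \ref{def:6ff}. For spaces this is in \cite{Bu}. It carries over to stacks because the units and counits are equivariant and invertibility can be checked on $X$.

\begin{ddd}
A functor from $C^{*}(\fX)$ to a presentable stable $\infty$-category is \emph{homological} if it
\begin{enumerate}
\item preserves the zero object and sends exact sequences to fibre sequences;
\item inverts homotopy equivalences;
\item inverts the inclusions $\pi A\pi\to A$ for full invariant multiplier projections $\pi$;
\item preserves countable filtered colimits.
\end{enumerate}
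We let $e:C^{*}(\fX)\to E(\fX)$ be the universal homological functor and put $E^{G}=E([X/G])$.
\end{ddd}

The category $E(\fX)$ is the localization of $\Fun(C^{*}(\fX)^{\op},\Sp)$ at the set of maps expressing these conditions. This is the approach of \cite{BD,Bu}. We shall not need a description by asymptotic morphisms.

\begin{prop}\label{prop:E}
The functor $E$ is a six functor formalism on $\Stk$ with canonical descent and \'etale pushforwards. Its cohomology theories $\Gamma^{E}_{H}$ are finitary and homotopy invariant.
\end{prop}

\begin{proof}
The functors $f^{*}$, $f_{!}$ and $A\otimes-$ preserve exact sequences, homotopies, full corners and countable filtered colimits. They therefore induce colimit-preserving functors on $E$, and natural transformations between their composites induce natural transformations. So $E(\fX)$ is presentably symmetric monoidal, and the properties in Definition \ref{def:6ff} pass from algebras to $E$.

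Clearly $E(\emptyset)\simeq0$. The exact sequence $0\to j_{!}j^{*}A\to A\to i_{!}i^{*}A\to0$ and the isomorphisms $j^{*}j_{!}\cong\id$ and $i^{*}i_{!}\cong\id$ give the recollements. For a directed union $j$ of open embeddings $j_{\alpha}$, the algebra $j_{!}j^{*}A$ is the inductive limit of the $j_{\alpha,!}j_{\alpha}^{*}A$. Every countable subfamily lies in a countable directed subfamily whose union is the whole union. So $e$ preserves this colimit, and canonical descent follows. The theory $\Gamma^{E}_{H}(T)\simeq e(C(T))$ is finitary and homotopy invariant by the definition of $e$.

Let $f$ be \'etale, given by a $G$-space $Y\to X$. We show that $f_{!}$ is left adjoint to $f^{*}$ on $E$; compare \cite{BP}. The diagonal of $Y\times_{X}Y$ is open and closed. The inclusion of the corresponding summand is a natural transformation $\eta:\id\to f^{*}f_{!}$.

The algebra $f_{!}1=C_{0}(Y)$ acts by compact operators on the equivariant Hilbert $C_{0}(X)$-module $\cE$ whose fibres are the spaces $\ell^{2}(Y_{x})$. The maps
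$$C_{0}(Y)\to\cK(\cE\oplus C_{0}(X))\leftarrow C_{0}(X)\ ,$$
of which the second is a full corner, define $\varepsilon:f_{!}1\to1$ in $E(\fX)$. Tensoring with $\varepsilon$ gives a transformation $f_{!}f^{*}\to\id$.

By the projection formula, the two triangle composites are $f^{*}F\otimes\tau$ and $f_{!}(F\otimes\tau)$, where $\tau=f^{*}\varepsilon\circ\eta:1\to1$. The diagonal gives an invariant unit section of $f^{*}\cE$, and $\tau$ is represented by the corner embedding of $C_{0}(Y)$ into $\cK(f^{*}\cE\oplus C_{0}(Y))$ at this section. A rotation makes it homotopic to the embedding at the second summand. Thus $\tau\simeq\id$, and we have an adjunction.

The base change and projection isomorphisms for $f_{!}$ are compatible with $\eta$. They are therefore the canonical maps of this adjunction.
\end{proof}

\subsection{The Baum--Connes localization}

Fix $\fX=[X/G]$. A $G$-algebra is \emph{proper} if it has the form $f_{!}A$ for a representable map $f$ with separated source. We use the following results on Le Gall's category $KK^{G}$.

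\begin{enumerate}
\item[(K1)] The category $KK^{G}$ is triangulated and has countable sums. The functor $C^{*}(\fX)\to KK^{G}$ is universal among homotopy invariant, split exact and equivariantly stable functors to additive categories; see \cite{BP}.
\item[(K2)] For every $A$ there is a morphism $\tilde A\to A$ in $KK^{G}$ which becomes invertible on every proper open subgroupoid, and such that $\tilde A$ lies in the localizing subcategory generated by the proper algebras. The map $K_{*}(\tilde A\rtimes_{r}G)\to K_{*}(A\rtimes_{r}G)$ is isomorphic to the assembly map, with domain $\Ktop_{*}(G,A)$ \cite{BP}.
\item[(K3)] If $G$ has the Haagerup property, then $C_{0}(X)$ is a retract in $KK^{G}$ of a proper algebra \cite{Tu}.
\end{enumerate}

By (K1), $e$ induces a functor from $KK^{G}$ to the homotopy category of $E^{G}$, which we also call $e$. It preserves triangles and countable sums and commutes with restriction and induction. The $K$-theory spectrum of the maximal crossed product is a homological functor. It induces a colimit-preserving functor
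$$\Lambda:E^{G}\to\Sp\ ,\qquad\Lambda(e(A))\simeq K(A\rtimes G)\ .$$

\begin{theorem}\label{thm:BC}
For every separable $G$-algebra $A$ we have $\lambda\rho(e(A))\simeq e(\tilde A)$ and
$$\Ktop_{*}(G,A)\cong\pi_{*}\Lambda(P\otimes e(A))\ .$$
If $A$ is proper, then $\rho$ induces an equivalence on $\map(e(A),F)$ for all $F$. If $G$ has the Haagerup property, then $\rho$ is an equivalence.
\end{theorem}

\begin{proof}
For a proper algebra $f_{!}A'$, Theorem \ref{thm:loc} gives
$$P\otimes f_{!}e(A')\simeq f_{!}(f^{*}P\otimes e(A'))\simeq f_{!}e(A')\ .$$
So proper algebras lie in the image of $\lambda$. This proves the assertion on mapping spectra, and shows that $e(\tilde A)$ lies in the image of $\lambda$.

By (K2), the map $e(\tilde A)\to e(A)$ is an equivalence on the charts of Lemma \ref{lem:slice}(1). By Lemma \ref{lem:slice}(2) it is an equivalence on all charts. Hence $e(\tilde A)\simeq\lambda\rho(e(A))\simeq P\otimes e(A)$.

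Maximal and reduced crossed products agree for proper algebras. So they have the same $K$-theory on the localizing subcategory which these generate, and the formula for $\Ktop$ follows from (K2).

Finally, under the Haagerup property, (K3) shows that the unit lies in the image of $\lambda$. Then $P\simeq1$ and $\lambda\rho\simeq\id$.
\end{proof}

\subsection{The Chern character}

Compactly supported cohomology $\Gamma_{c}(T,M)$ with coefficients in a spectrum $M$ is covariant for \'etale maps and is a cosheaf \cite{Vo}. The homology of $G$ is
$$H_{*}(G,M):=\pi_{*}\colim_{\Delta^{\op}}\Gamma_{c}(G^{(\bullet)},M)\ .$$
For an abelian group $M$ this is the homology of \cite{CM}, and for ample groupoids it is the one in \cite{Ma}.

Let $\hat X_{n}\subseteq G$ be the set of isotropy elements of order exactly $n$. It is closed, because $X$ is open and closed in $G$. We put $\hat G_{n}=G\ltimes\hat X_{n}$ and $\hat G=\coprod_{n\ge1}\hat G_{n}$. Write $C_{n}=\Z/n$, with generator $\gamma_{n}$. There is a tautological map
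$$f_{n}:\hat X_{n}\times BC_{n}\to\fX\ ,$$
which over $g$ sends $\gamma_{n}$ to $g$.

We work in $E_{\C}=E\otimes\Mod_{\C}$, which inherits all properties in Proposition \ref{prop:E}. We keep the notation $P$, $\rho$ and $\Lambda$ for the complexifications. For a finite group $K$, the ring $KK^{K}(\C,\C)\otimes\C=R(K)\otimes\C$ of class functions acts on the unit of $E_{\C}(BK)$. Let $\epsilon_{n}\in E_{\C}(BC_{n})$ be the summand of the unit cut out by the indicator function of $\gamma_{n}$. We use the same symbol for its pullback to a stack over $BC_{n}$.

\begin{lem}\label{lem:artin}\mbox{}
\begin{enumerate}
\item If $C_{n}$ acts on $U$ without fixed points, then $\epsilon_{n}\simeq0$ on $[U/C_{n}]$.
\item If $F\in E_{\C}(\fX)$ satisfies $\epsilon_{m}\otimes f_{m}^{*}F\simeq0$ for all $m$, then $\rho(F)\simeq0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Locally the map to $BC_{n}$ factors through a proper subgroup, and on such a subgroup the indicator function of $\gamma_{n}$ vanishes.

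(2) By Corollary \ref{kor:kernel} it suffices to show that the pullback $F'$ of $F$ along a representable map $T\times BK\to\fX$ vanishes. For $k\in K$ of order $m(k)$, let $\kappa_{k}:BC_{m(k)}\to BK$ send the generator to $k$. Let $\delta_{k}$ be the indicator function of $k$ on $\langle k\rangle$. The formula for induced characters gives
$$1=\sum_{k\in K}\frac{m(k)}{|K|}\,\Ind_{\langle k\rangle}^{K}\delta_{k}\ .$$
For a subgroup $L\subseteq K$ and $x\in R(L)$, the class $\Ind_{L}^{K}x$ in $KK^{K}(\C,\C)$ is the composite of the unit map $\C\to C(K/L)$, the endomorphism of $C(K/L)$ induced from $x$, and the class of $\ell^{2}(K/L)$. Hence $\Ind^{K}_{\langle k\rangle}\delta_{k}$ factors through $\kappa_{k,\sharp}\epsilon_{m(k)}$. It follows that $F'$ is a retract of
$$\bigoplus_{k\in K}\kappa_{k,\sharp}\big(\epsilon_{m(k)}\otimes\kappa_{k}^{*}F'\big)\ .$$
Locally on $T$, a representable map $T\times BC_{m}\to\fX$ factors through $f_{m}$ over $BC_{m}$. So every summand vanishes.
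\end{proof}

Let $\cN_{n}$ be the following category. An object is a space $\Omega$ with an \'etale map to $X$, a free and proper left $G$-action, and a commuting free right $C_{n}$-action over $X$. Morphisms are the equivariant maps over $X$; they are \'etale. Binary products are fibre products over $X$.

Put $U_{\Omega}=G\backslash\Omega$. Then $[U_{\Omega}/C_{n}]$ is the stack over $\fX$ given by the $G$-space $\Omega/C_{n}$. So we have an \'etale chart
$$BC_{n}\xleftarrow{\ q_{\Omega}\ }[U_{\Omega}/C_{n}]\xrightarrow{\ p_{\Omega}\ }\fX\ ,$$
functorial in $\Omega$. We also put
$$\hat\Omega=\{(g,\omega)\in\hat X_{n}\times_{X}\Omega\ :\ g\omega=\omega\gamma_{n}\}\ .$$
This is a free and proper $G$-space which is \'etale over $\hat X_{n}$, and $G\backslash\hat\Omega$ is the fixed point set $U_{\Omega}^{C_{n}}$. The functor $\Omega\mapsto\hat\Omega$ sends binary products to fibre products over $\hat X_{n}$.

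The images of the spaces $\hat\Omega$ cover $\hat X_{n}$. Indeed, given $g$, apply Lemma \ref{lem:slice}(1) to $\langle g\rangle$ and let $\Omega$ be the space of arrows with source in $V$.

Define
$$Q_{n}:=\colim_{\Omega\in\cN_{n}}p_{\Omega,\sharp}\,q_{\Omega}^{*}\epsilon_{n}\ \in E_{\C}(\fX)\ .$$
The inclusion $\epsilon_{n}\to1$ and the counits give a map $Q_{n}\to1$.

\begin{prop}\label{prop:split}
In $E_{\C}(\fX)$ we have $P\simeq\bigoplus_{n\ge1}Q_{n}$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:loc} the sum lies in the image of $\lambda$. So it suffices to show that $\rho$ inverts $\bigoplus_{n}Q_{n}\to1$. By Lemma \ref{lem:artin}(2), we may check this after applying $\epsilon_{m}\otimes f_{m}^{*}(-)$.

Let $\Omega\in\cN_{n}$. The pullback of $p_{\Omega}$ along $f_{m}$ is given by the space
$$V=\hat X_{m}\times_{X}(\Omega/C_{n})\ ,$$
which is \'etale over $\hat X_{m}$ and on which $\gamma_{m}$ acts by $(g,[\omega])\mapsto(g,[g\omega])$. The fixed point set is open and closed, and by Lemma \ref{lem:artin}(1) the object $\epsilon_{m}$ vanishes on its complement.

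At a fixed point we have $g\omega=\omega a$ for a unique $a\in C_{n}$, which is locally constant. Near this point $q_{\Omega}^{*}\epsilon_{n}$ is the pullback of $\epsilon_{n}$ along the homomorphism $C_{m}\to C_{n}$ sending $\gamma_{m}$ to $a$. Multiplying the two indicator functions, we see that $\epsilon_{m}\otimes q_{\Omega}^{*}\epsilon_{n}$ vanishes where $a\neq\gamma_{n}$, and maps by an equivalence to $\epsilon_{m}$ where $a=\gamma_{n}$.

Both actions on $\Omega$ are free, so $a=\gamma_{n}$ forces $m=n$. For $m=n$ this locus is $\hat\Omega/C_{m}$. It depends functorially on $\Omega$. By base change we conclude that
$$\epsilon_{m}\otimes f_{m}^{*}\bigoplus_{n}Q_{n}\ \simeq\ \epsilon_{m}\otimes\colim_{\Omega\in\cN_{m}}L(\hat\Omega/C_{m})\ ,$$
compatibly with the maps to $\epsilon_{m}$. Here
$$L:\Shv(\hat X_{m},\An)\to E_{\C}(\hat X_{m}\times BC_{m})$$
is the colimit-preserving functor which sends an \'etale space $s:W\to\hat X_{m}$ to $(s\times\id)_{\sharp}1$. It exists by descent for open coverings.

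By Lemma \ref{lem:cech}, the colimit of the sheaves $\hat\Omega$ is the final sheaf. The group $C_{m}$ acts freely on $\hat\Omega$, naturally in $\Omega$. So the colimit of the sheaves $\hat\Omega/C_{m}$ is the constant sheaf on the classifying space of $C_{m}$. This space has the complex homology of a point. Hence $\colim L(\hat\Omega/C_{m})\to1$ is an equivalence.
\end{proof}

\begin{prop}\label{prop:homology}
We have $\pi_{*}\Lambda(Q_{n})\cong H_{*}(\hat G_{n},KU\otimes\C)$.
\end{prop}

\begin{proof}
Write $C=C_{n}$ and consider the two functors on $\cN_{n}$
$$\Phi(\Omega)=\Lambda(p_{\Omega,\sharp}q_{\Omega}^{*}\epsilon_{n})\ ,\qquad\Psi(\Omega)=\Gamma_{c}(U_{\Omega}^{C},KU\otimes\C)\ .$$
We reduce to open embeddings, compare $\Phi$ and $\Psi$ there, and then compute the colimit of $\Psi$.

\emph{Step 1.} Both functors have the following property. Suppose that a family of invariant open subsets of $\Omega$ is closed under binary intersections and that its images cover $U_{\Omega}^{C}$. Then the colimit of the functor over this family is its value at $\Omega$. For $\Psi$ this is the cosheaf property. For $\Phi$, Lemma \ref{lem:cover} identifies the colimit with the value on the union. This is the value at $\Omega$ by localization and Lemma \ref{lem:artin}(1).

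Let $\cN_{n}^{\circ}\subseteq\cN_{n}$ be the subcategory with all objects and the injective morphisms. We claim that a functor with the above property is left Kan extended from $\cN_{n}^{\circ}$. The relevant comma category $\cI$ over $\Omega$ has as objects all morphisms $\Omega'\to\Omega$, and as morphisms the injective maps over $\Omega$. Let $\cI_{0}$ be the full subcategory of injective $\Omega'\to\Omega$. It has the final object $\Omega$.

For $\Omega'$ in $\cI$, the slice of $\cI_{0}$ over $\Omega'$ is the poset of invariant open subsets of $\Omega'$ which map injectively to $\Omega$. Their images cover $U_{\Omega'}^{C}$, since $U_{\Omega'}\to U_{\Omega}$ is \'etale and a fixed point has arbitrarily small invariant neighbourhoods. So the restriction of the functor to $\cI$ is left Kan extended from $\cI_{0}$, and its colimit is the value at $\Omega$. This proves the claim. In particular the colimits of $\Phi$ and $\Psi$ may be computed over $\cN_{n}^{\circ}$.

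\emph{Step 2.} For a $C$-algebra $M$, Proposition \ref{prop:E} gives
$$p_{\Omega,\sharp}q_{\Omega}^{*}e(M)\simeq e\big((C_{0}(\Omega)\otimes M)^{C}\big)\ .$$
The units $\eta$ of the adjunctions are $*$-homomorphisms compatible with open embeddings. So on $\cN_{n}^{\circ}$ this identification is natural, with the right side functorial by extension by zero.

By the equivalence theorem for groupoid crossed products \cite{MW}, a completion of $C_{c}(\Omega,M)$ is an imprimitivity bimodule between
$$(C_{0}(\Omega)\otimes M)^{C}\rtimes G\qquad\text{and}\qquad(C_{0}(U_{\Omega})\otimes M)\rtimes C\ .$$
Its linking algebra is functorial in $M$ and in $\Omega\in\cN_{n}^{\circ}$, and $K$-theory inverts the two corner inclusions. Both sides are homological in $M$, so the resulting equivalence extends to $M\in E_{\C}(BC)$. Writing $K^{C}$ for the functor on $E_{\C}(BC)$ induced by $K(-\rtimes C)\otimes\C$, we obtain a natural equivalence
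$$\Phi(\Omega)\simeq K^{C}\big(e(C_{0}(U_{\Omega}))\otimes\epsilon_{n}\big)\ .$$

Put $T=U_{\Omega}^{C}$ and consider the natural maps
$$K^{C}\big(e(C_{0}(U_{\Omega}))\otimes\epsilon_{n}\big)\to K^{C}\big(e(C_{0}(T))\otimes\epsilon_{n}\big)\leftarrow K(C_{0}(T))\otimes\C\ .$$
The first is restriction. It is an equivalence by Lemma \ref{lem:artin}(1). The second is induced by the averaging projection in $C^{*}(C)$, followed by the projection $1\to\epsilon_{n}$. It is an equivalence because $K_{*}(C_{0}(T)\rtimes C)\cong K_{*}(C_{0}(T))\otimes R(C)$ and the trivial character is nonzero at $\gamma_{n}$.

The proof of Proposition \ref{prop:trivial} identifies $e(C(-))$ with sheaf cohomology on $\CH$. Passing to one-point compactifications and applying $K$, we get $K(C_{0}(T))\simeq\Gamma_{c}(T,KU)$, naturally for open embeddings. Thus $\Phi\simeq\Psi$ on $\cN_{n}^{\circ}$.

\emph{Step 3.} The functor $\Gamma_{c}(-,KU\otimes\C)$ is a cosheaf on the site of spaces which are \'etale over $[\hat X_{n}/G]$. The functor $\Omega\mapsto G\backslash\hat\Omega=U^{C}_{\Omega}$ takes values in this site and preserves binary products, and its values cover $[\hat X_{n}/G]$. By Lemma \ref{lem:cech}, $\colim_{\cN_{n}}\Psi$ is the value of the cosheaf on the final sheaf. The \v{C}ech nerve of $\hat X_{n}\to[\hat X_{n}/G]$ computes the same value, and this \v{C}ech nerve is $\hat G_{n}^{(\bullet)}$.
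\end{proof}

\begin{theorem}\label{thm:chern}
For every \'etale groupoid $G$ there is an isomorphism
$$\Ktop_{*}(G)\otimes\C\cong\bigoplus_{k\in\Z}H_{*+2k}(\hat G,\C)\ .$$
If the isotropy groups of $G$ are torsion free, then integrally $\Ktop_{*}(G)\cong H_{*}(G,KU)$.
\end{theorem}

\begin{proof}
Theorem \ref{thm:BC} and Propositions \ref{prop:split} and \ref{prop:homology} give
$$\Ktop_{*}(G)\otimes\C\cong\bigoplus_{n\ge1}H_{*}(\hat G_{n},KU\otimes\C)\ .$$
We have $KU\otimes\C\simeq\bigoplus_{k}\Sigma^{2k}\C$, and homology commutes with sums of coefficients and with disjoint unions. This proves the first assertion.

Suppose that the isotropy groups are torsion free. The object $\colim_{\cN_{1}}p_{\Omega,\sharp}1$ of $E^{G}$ lies in the image of $\lambda$. By Lemmas \ref{lem:slice}(2) and \ref{lem:cover}, its map to $1$ is an equivalence on every chart. So it is $P$. For $n=1$ we have $\epsilon_{1}=1$, and the proof of Proposition \ref{prop:homology} does not use complex coefficients. It gives $\pi_{*}\Lambda(P)\cong H_{*}(G,KU)$.
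\end{proof}

\begin{kor}
If the Baum--Connes assembly map of $G$ is a rational isomorphism, then
$$K_{i}(C^{*}_{r}(G))\otimes\C\cong\bigoplus_{k\in\Z}H_{i+2k}(\hat G,\C)\ ,\qquad i=0,1\ .$$
By \cite{Tu} this applies to every amenable \'etale groupoid.
\end{kor}

For ample groupoids this is the revised rational HK conjecture of \cite{DW}.

\end{document}
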